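# Edge Universality for the Sachdev–Ye–Kitaev Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Sachdev–Ye–Kitaev Hamiltonian of $n$ Majorana fermions with Gaussian $q$-body couplings, $4\mid q$, on a parity sector of dimension $N=2^{n/2-1}$. We locate the interaction order at which its extreme eigenvalues begin to follow random matrix theory. Let $\alpha_*\approx0.174$ be the point where the binary entropy equals $2/3$, and let $q/n\to\alpha\le1/2$.

1. If $\alpha>\alpha_*$, the edge eigenvalues converge on the scale $N^{-2/3}$ to the Airy$_\beta$ process, with $\beta=1,2,4,2$ for $n\equiv0,2,4,6\pmod 8$. In particular, the ground state energy has Tracy–Widom fluctuations.
2. If $\alpha<\alpha_*$, the ground state energy is not tight on that scale, whatever the centering.

The proof carries the Chebyshev expansion and mixing principle of Liu and Zou from independent entries to a many-body Hamiltonian. The unmixed part of each diagram is controlled by a free-fermion determinant.

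## 1 Introduction

### 1.1 Random many-body Hamiltonians

A Wigner matrix of size $N$ contains about $N^2$ independent random variables. A many-body Hamiltonian contains far fewer, yet its local spectral statistics are expected to be the same. The standard test case is the Sachdev–Ye–Kitaev (SYK) model [SY, Ki]. Numerical work shows Wigner–Dyson statistics, with a symmetry class that depends on $n$ modulo $8$ [YLX, C+].

The spectral edge is more delicate. The lowest eigenvalue has been compared numerically with the Tracy–Widom law [GV]. However, collective fluctuations move the whole spectrum [JV], and physical arguments separate "dense" systems, which have a random matrix edge, from "sparse" ones, which do not [A+]. Raising $q$ takes the SYK model from one kind to the other.

> **Question.** *For which interaction orders, if any, does the spectral edge of the SYK model behave like that of the Gaussian ensembles?*

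### 1.2 Model and main results

Let $n$ be even. Let $\psi_1,\dots,\psi_n$ be Hermitian matrices of size $2^{n/2}$ with $\psi_i\psi_j+\psi_j\psi_i=2\delta_{ij}$. For a set $I=\{i_1<\dots<i_{2l}\}\subset[n]$ of even size, put $P_I=\mathrm i^{\,l}\psi_{i_1}\cdots\psi_{i_{2l}}$. These are Hermitian involutions, and
$$P_IP_K=(-1)^{|I\cap K|}P_KP_I. \tag{1.1}$$
We restrict them to the parity sector $\mathcal H=\ker(P_{[n]}-1)$, of dimension $N=2^{n/2-1}$. There $P_{I^c}=\pm P_I$, and one representative of each class $\{I,I^c\}$ gives an orthogonal basis of $\mathrm{End}(\mathcal H)$.

**Definition 1.1 (SYK model).** Let $0<q<n$, $4\mid q$ and $D=\binom nq$. With independent standard Gaussians $g_I$, set
$$H=D^{-1/2}\sum_{|I|=q}g_IP_I\quad\text{on }\mathcal H.$$
Let $\beta=1,2,4,2$ for $n\equiv0,2,4,6\pmod8$. Write $\lambda_1\ge\lambda_2\ge\cdots$ for the eigenvalues, counting each Kramers pair once when $\beta=4$. Their number is $N_\beta$, where $N_1=N_2=N$ and $N_4=N/2$.

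The Airy$_\beta$ process is normalized as in [RRV]. It is the limit of $N_\beta^{2/3}(\lambda_i-2)$ for the Gaussian ensemble with limiting spectrum $[-2,2]$.

**Theorem 1.2 (Edge universality and its threshold).** *Let $n\to\infty$ in a fixed even residue class modulo $8$, with $q=q(n)$.*

*(i) Suppose $D\gg N^{4/3+2\gamma}$ for some fixed $\gamma\in(0,1/4]$. There are deterministic numbers $E_n=2+O(N^{-1/3-2\gamma})$ such that, for every fixed $k$, the vector*
$$\big(N_\beta^{2/3}(\lambda_i-E_n)\big)_{i\le k}$$
*converges in distribution to the $k$ largest points of the Airy$_\beta$ process.*

*(ii) Suppose $D\ll N^{4/3}$. Then, for every fixed $K$,*
$$\limsup_{n\to\infty}\ \sup_{E\in\mathbb R}\ \mathbb P\big(|\lambda_1-E|\le KN^{-2/3}\big)\le\tfrac12 .$$

**Remark 1.1.** If $q/n\to\alpha$, then $D=N^{2\mathsf h(\alpha)+o(1)}$, where $\mathsf h$ is the binary entropy. The threshold is therefore $\mathsf h(\alpha)=2/3$. If $\mathsf h(\alpha)>5/6$, one can choose $\gamma>1/6$ and replace $E_n$ by $2$.

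**Remark 1.2.** Since $-H$ has the law of $H$, the theorem also describes the ground state. Conjugation by $\psi_1$ shows that the other parity sector has the same spectral law.

**Remark 1.3.** The theorem does not resolve the critical window $D=N^{4/3+o(1)}$. Part (ii), which includes every fixed $q$, excludes the random matrix scale but does not identify a limit on a larger scale. The main content is part (i).

### 1.3 Previous results

**The SYK spectrum.** Erdős and Schröder [ES] found the limiting density of states of quantum spin glasses, and Feng, Tian and Wei [FTW] that of the SYK model. For $\sqrt n\ll q\le n/2$ it is the semicircle. The inequalities of Bandeira, Boedihardjo and van Handel [BBH] give $\mathbb E\|H\|\le2+C(N/D)^{1/4}(\log N)^{3/4}$, an error much larger than $N^{-2/3}$. The mechanism behind part (ii) is known in physics [JV]. To our knowledge, no Tracy–Widom limit had been proved for the SYK model at any interaction order.

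**Correlated random matrices.** Edge universality is known under flatness and decay of correlations [AEKS]. Flatness requires $\operatorname{Var}\langle u,Hu\rangle=O(1/N)$ for unit vectors $u$. For a Fock basis vector this variance is $\binom{n/2}{q/2}/\binom nq$. When $\alpha\ne1/2$, that exceeds $1/N$ by a power of $N$.

**The method of moments.** High moments were used at the edge by Soshnikov [So], and Chebyshev moments by Feldheim and Sodin [FS, Sod]. Our starting point is the work of Liu and Zou [LZ1], continued in [LZ2]. For Gaussian matrices with independent entries, they expand Chebyshev moments exactly in ribbon graphs whose edges carry a random walk. They then deduce universality from the mixing of that walk. Their earlier paper [LZ0] removes a shift of the edge by renormalizing tadpole diagrams.

### 1.4 Key contributions

1. **Mixing on the hypercube.** Here the walk flips $q$ random coordinates of $\{0,1\}^n$. Its equilibrium produces the Gaussian ensemble. Its other Fourier modes are the massive modes of the physical analysis in [AB]. The remainder has signs, so the positive spanning-tree bounds of [LZ1] no longer suffice.
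2. **A determinant bound.** We bound each remainder diagram by $\det(1-U)$ for a unitary non-backtracking operator $U$, in the spirit of Kac and Ward [KW]. Two vanishing traces of $U$ give exactly the exponent $4/3$. The estimate of a determinant by traces is of the type studied in [CV].
3. **Summation to all orders.** We reduce ladders and loops, as is done for tensor models [GS]. We then count diagrams through local moves, an idea from [STT].

### 1.5 Structure of this paper

Section 2 gives the expansion and Section 3 estimates its remainder. Section 4 compares mixed moments and proves Theorem 1.2. Section 5 lists further questions.

**Notation.** We write $f\ll g$ for $f/g\to0$. Constants $C,c$ may depend on $\gamma$ and on the number of traces, but not on $n$. The Chebyshev polynomials are $U_k(\cos\phi)=\sin((k+1)\phi)/\sin\phi$. Until the proof of part (ii), we assume the hypothesis of part (i), take $n$ large, and put
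$$\Lambda=N^{1/3-\gamma},\qquad \epsilon=N^{-1/3-\gamma},\qquad \rho=\tfrac34,\qquad M=\lfloor N^{1/3}(\log N)^{3/5}\rfloor .$$
Then $N/\sqrt D\ll\Lambda$, $\ \epsilon^2\le\Lambda^2/N=\epsilon N^{-\gamma}$, and $1/6\le q/n\le5/6$.

## 2 Chebyshev moments for the SYK model

### 2.1 The reference ensemble and the random walk

Let $X_0=N^{-1}\sum_{|I|\equiv0\ (4)}g_IP_I$, and let $G$ be a GUE matrix with $\mathbb E|G_{ab}|^2=1/N$. The following lemma is the symmetry classification of [YLX].

**Lemma 2.1.** *If $\beta=2$, then $X_0$ has the law of $G$. Otherwise, in a suitable orthonormal basis, it has the law of $(G+G^\sharp)/\sqrt2$, where $A^\sharp=\Theta A^T\Theta^{-1}$. Here $\Theta$ is the identity for $\beta=1$ and the standard symplectic matrix for $\beta=4$, and $P_I^\sharp=P_I$ when $4$ divides $|I|$.*

*Proof.* If $n\equiv2\pmod4$, each class $\{I,I^c\}$ has exactly one member of size divisible by $4$. This gives the first claim.

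If $4\mid n$, reversing products of the $\psi_i$ fixes $P_{[n]}$. It thus defines an involutive anti-automorphism $\sharp$ of $\mathrm{End}(\mathcal H)$ that commutes with adjoints, with $P_I^\sharp=(-1)^{|I|/2}P_I$. Such a map is of orthogonal or symplectic type. Its fixed space has dimension
$$\tfrac18\big(2^n+2\operatorname{Re}(1+\mathrm i)^n\big)=\tfrac12N\big(N+(-1)^{n/4}\big),$$
which decides the type. Each fixed basis element occurs twice in $X_0$, so its coefficient has variance $2/N^2$, as required. ∎

For $|\sigma-1|\le\epsilon/2$, define
$$X=\sqrt\sigma\,H,\qquad p(I)=D^{-1}\mathbf 1_{|I|=q},\qquad p_0(I)=N^{-2}\mathbf 1_{|I|\equiv0\ (4)},\qquad t=\sigma p-p_0 .$$
Let $Y=\sum_I\sqrt{t(I)}\,g_I'P_I$, with new independent Gaussians and complex square roots. Then $\mathbb E\,X^{\otimes2}=\mathbb E(X_0+Y)^{\otimes2}$. By Wick's formula, a polynomial in the entries has the same expectation for $X$ as for $X_0+Y$. The matrix $Y$ is not Hermitian, but $Y^\sharp=Y$ when $\beta\ne2$.

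Convolution below is with respect to symmetric difference, and $\hat t(K)=\sum_It(I)(-1)^{|I\cap K|}$.

**Lemma 2.2 (Mixing).** *We have $|\hat t(K)|\le\rho$ for all $K\subset[n]$, and $\hat t(\emptyset)=\sigma-1+O(1/N)$. Moreover,*
$$N\|t\|_2\ll\Lambda,\qquad N\|t\|_\infty\ll\Lambda^2/N,\qquad \|t^{*w}\|_1\le Cw\quad(1\le w\le M).$$

*Proof.* First,
$$\hat p_0(K)=\frac1{4N^2}\sum_{\omega^4=1}(1+\omega)^{n-|K|}(1-\omega)^{|K|}=\mathbf 1_{K\in\{\emptyset,[n]\}}+O(1/N).$$
Also $\hat p(\emptyset)=\hat p([n])=1$. For any other $K$, fix $i\in K$ and $i'\notin K$. Exchanging $i$ and $i'$ reverses the sign $(-1)^{|I\cap K|}$ whenever $I$ contains exactly one of them. Hence
$$|\hat p(K)|\le1-\frac{2q(n-q)}{n(n-1)}\le\frac{13}{18}.$$
This proves the claims on $\hat t$. The $\ell^2$ and $\ell^\infty$ bounds follow from $N/\sqrt D\ll\Lambda$.

Finally, $(\sigma p)^{*w}-t^{*w}=\sum_{i<w}t^{*i}*p_0*(\sigma p)^{*(w-1-i)}$. Since $\sigma^M\to1$, each term has $\ell^2$ norm at most $2\|p_0\|_2\le C/N$. Its $\ell^1$ norm is therefore at most $C$. ∎

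### 2.2 Ribbon graph expansion

**Definition 2.3 (Network).** A *network* consists of $b$ oriented circles carrying $2j$ points, which are paired by $j$ chords. Give each chord $v$ a set $I_v$, put $P_{I_v}$ at both of its ends, and define
$$\operatorname{val}=\sum_{(I_v)}\ \prod_vt(I_v)\prod_{\text{circles}}\operatorname{Tr}\Big(\text{ordered product around the circle}\Big).$$
Shrinking each chord to a vertex gives a $4$-regular multigraph whose edges are the arcs between consecutive points. Graph terms refer to this multigraph, and loops and double edges count as cycles. Each vertex lies on two *strands*, one through each end of its chord. A *rooted* network has a distinguished edge. Networks are counted up to isomorphism.

Now take $s$ oriented polygons with $k_1,\dots,k_s\ge1$ sides, each with one marked corner. A *configuration* consists of three choices:

- a label $X_0$ or $Y$ for each side;
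- a gluing of the $X_0$-sides in pairs, in opposite directions or, if $\beta\ne2$, in either direction;
- a pairing of the $Y$-sides.

The glued pairs are the edges of a ribbon graph, whose vertices we call *discs*. Around each disc we read a cyclic sequence of half-edges, letters $Y$ and marks. A disc without letters is *plain*. The other discs, once oriented, form a network, and its components are the *clusters*. A *fold* is a disc carrying one half-edge and nothing else.

**Proposition 2.4.** *We have*
$$\mathbb E\prod_{i=1}^s\operatorname{Tr}U_{k_i}(X/2)=\sum_{\substack{\text{configurations}\\ \text{without folds}}}\pm\,N^{\#\text{plain discs}-\#\text{edges}}\prod_{\text{clusters}}\operatorname{val}. \tag{2.1}$$
*The terms without clusters sum to the same expectation for $X_0$.*

*Proof.* Expand $\prod_i\operatorname{Tr}(X_0+Y)^{k_i}$ and apply Wick's formula to $X_0$. By Lemma 2.1, each edge gives $1/N$, and a disc with $l$ letters gives $\pm\operatorname{Tr}Y^l$. For $\beta\neq2$ this uses $\Theta Y^T=Y\Theta$, and signs arise only for $\beta=4$. Wick's formula for $Y$ then gives the right side of (2.1), with folds allowed.

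Next, $U_k(x/2)=\sum_F(-1)^{|F|}x^{k-2|F|}$, where $F$ ranges over families of disjoint consecutive pairs in $[k]$. A fold is such a pair of $X_0$-sides glued in opposite directions, and it contracts to the identity matrix. So passing from powers to Chebyshev polynomials multiplies each configuration by $\sum_F(-1)^{|F|}$, summed over the subsets of its folds. This sum vanishes unless there are no folds. Setting $Y=0$ gives the last claim. ∎

## 3 Analysis of networks

This section proves the following estimate.

**Theorem 3.1.** *There is $\delta=\delta(\gamma)>0$ such that, uniformly in $|\sigma-1|\le\epsilon/2$,*
$$\sum_{\substack{\text{rooted connected networks}\\ 2\le j\le M}}e^{\delta j}\,|\operatorname{val}|\le C\Lambda^2 .$$

### 3.1 Invariant tensors

The group $\mathrm{Spin}(n)$ acts unitarily on $\mathcal H$. By a *tensor* we mean an operator on $\mathcal H\otimes\mathcal H$ that commutes with every $g\otimes g$. It has two incoming and two outgoing legs. The value of a network is the contraction of copies of the tensor
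$$T=\sum_It(I)P_I\otimes P_I,$$
one at each vertex. We also allow other tensors at the vertices.

A *channel* is a partition of the four legs into two pairs, its *sides*. We write $\|R\|_{\mathsf c}$ for the operator norm of $R$ from one side of $\mathsf c$ to the other, and $|R|$ for the Hilbert–Schmidt norm. The sides of the *direct* channel are the two strands. The *parallel* channel separates incoming from outgoing legs. The third is the *exchange* channel.

**Lemma 3.2.** *(a) For either matching of incoming with outgoing legs, a tensor can be written as $R=\sum_{|I|\text{ even}}r(I)P_I\otimes P_I$. Here $r(I)$ depends only on $|I|$, $\ \|r\|_2\le|R|/N$, and $\|r\|_1\le|R|$.*

*(b) Joining an incoming leg to an outgoing leg gives a scalar, called a partial trace. Its modulus is at most $\|R\|_{\mathsf c}$, where $\mathsf c$ has these two legs as a side.*

*(c) Let $R$ be obtained by contracting a side of $R_1$ with a side of $R_2$. Write $\mathsf c$ for the corresponding channel of all three tensors. Then*
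$$|R|\le\min\big(|R_1|\|R_2\|_{\mathsf c},\ \|R_1\|_{\mathsf c}|R_2|\big),\qquad \|R\|_{\mathsf c}\le\|R_1\|_{\mathsf c}\|R_2\|_{\mathsf c},\qquad \|R\|_{\mathsf c'}\le\frac{|R_1||R_2|}N\quad(\mathsf c'\ne\mathsf c).$$
*A partial trace of $R$ over a side of $\mathsf c$ is a product of partial traces of $R_1$ and $R_2$.*

*Proof.* (a) Expand $R$ in the basis $P_I\otimes P_K$. Invariance under conjugation by even monomials forces $K\in\{I,I^c\}$. Choose $r(I)=r(I^c)$. Invariance under signed permutations shows that $r$ depends only on $|I|$. There are $2N^2$ even sets and $|R|^2=2N^2\|r\|_2^2$, which gives both bounds.

(b) By Schur's lemma the result is a scalar. It is the eigenvalue of the identity matrix in that channel. This also proves the last assertion of (c).

(c) Contraction preserves invariance, and the first two bounds are standard. In channel $\mathsf c$, the trace norm of $R$ is at most $|R_1||R_2|$.

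By (a), in every channel a tensor is diagonal in an orthonormal basis whose vectors, viewed as matrices, are unitaries divided by $\sqrt N$. In the direct and exchange channels this basis is $P_K/\sqrt N$. In the parallel channel it is a joint eigenbasis of the commuting operators $P_I\otimes P_I$. The reduced density matrix of a joint eigenvector commutes with every $P_I$, so it is scalar, as needed.

The projection onto such a vector has norm $1/N$ in the other two channels. This gives the third bound. ∎

The exchange eigenvalues of $T$ are among the numbers $\hat t(K)$, by (1.1). So are its parallel eigenvalues, since $P_I\otimes P_I=\prod_{i\in I}\psi_i\otimes\psi_i$ is a product of commuting involutions when $4$ divides $|I|$. Its direct eigenvalues are $N(t(I)+t(I^c))$. Lemma 2.2 now gives
$$|T|\le\rho\Lambda,\qquad \|T\|_{\rm exchange},\ \|T\|_{\rm parallel}\le\rho,\qquad \|T\|_{\rm direct}\le\rho\Lambda^2/N. \tag{3.1}$$
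The partial traces of $T$ are $\hat t(\emptyset)$ and $O(1/N)$, so they have modulus at most $\rho\epsilon$.

### 3.2 A determinant bound

**Proposition 3.3.** *There are $L\in\mathbb N$ and $\eta\in(0,1)$, depending only on $\gamma$, with the following property. Consider a network with $h\ge1$ vertices carrying tensors $R_v$ with $|R_v|\le\omega_v\Lambda$. Allow arbitrary products of the $P_I$ to be inserted on its edges.*

*(a) If its graph is simple, then $|\operatorname{val}|\le N^{-\gamma h/2}\prod_v\omega_v$.*

*(b) If its graph does not contain $\eta h$ vertex-disjoint cycles of length at most $L$, then $|\operatorname{val}|\le N^{-(2/3+\gamma/2)h}\prod_v\omega_v$.*

*Proof.* **Step 1: Separating the fermions.** This factorization is familiar from moment computations [GJV]. Write each $R_v$ as in Lemma 3.2(a). The trace on $\mathcal H$ is the average of two traces on the full space, with and without an inserted $P_{[n]}$. It is thus enough to treat full traces.

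Cut each circle and place the resulting words one after another. For $x\in\{0,1\}^h$, let $\operatorname{cr}(x)$ count the crossings among the chords $v$ with $x_v=1$. A full trace vanishes unless every $\psi_i$ occurs an even number of times in its word, and in that case the word is a scalar.

Put $x^i_v=\mathbf 1_{i\in I_v}$. Use (1.1) to move the insertions to the front and to bring paired operators together. Up to a constant phase, the product of the traces becomes $\prod_{i=1}^nF_i(x^i)$, where
$$F_i(x)=2^{b/2}(-1)^{\operatorname{cr}(x)+l_i(x)}\,\mathbf 1\{\text{the number of chosen points on each circle has a prescribed parity}\}.$$
The linear form $l_i$ and the parities depend only on the insertions.

Extended by zero to odd sets, $r_v$ is a symmetric vector in $(\mathbb C^2)^{\otimes n}$. Therefore
$$r_v=(n+1)\int\langle\varphi^{\otimes n},r_v\rangle\,\varphi^{\otimes n}\,d\varphi,$$
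where $\varphi$ is uniform on the unit sphere of $\mathbb C^2$. It follows that
$$|\operatorname{val}|\le\prod_v\frac{(n+1)|R_v|}{N}\cdot\Big(\max_i\ \sup_{(\varphi_v)}\Big|\sum_xF_i(x)\prod_v\varphi_v(x_v)\Big|\Big)^n. \tag{3.2}$$

If $F_i\not\equiv0$, translate $x$ by a point of its support. All prescribed parities become even, and $\operatorname{cr}$ changes by an affine function modulo $2$. The translation and the linear signs can be absorbed into the unit vectors $\varphi_v$. We may therefore assume even parities and $l_i=0$. By continuity, we may also take $\varphi_v=(1,z_v)/\sqrt{1+|z_v|^2}$. Call the resulting sum $\mathcal A$.

**Step 2: A unitary operator.** Define two skew matrices indexed by the $2h$ points. The matrix $Z$ has $Z_{ab}=z_v$ when $a<b$ are the ends of $v$. The matrix $S$ has $S_{ab}=1$ when $a<b$ lie on the same circle. Their other entries above the diagonal vanish.

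For a set $A$ of points, $\operatorname{Pf}Z_A$ vanishes unless $A$ is a union of chords, and then it equals $(-1)^{\operatorname{cr}}\prod z_v$. Also, $\operatorname{Pf}S_A$ is the indicator that $A$ meets every circle in an even number of points. The minor summation formula $(\sum_A\operatorname{Pf}Z_A\operatorname{Pf}S_A)^2=\det(1-ZS)$ gives
$$\mathcal A^2\prod_v(1+|z_v|^2)=2^b\det(1-ZS).$$
Let $O$ be the cyclic shift on each circle, with a minus sign at the cut. On a circle with $l$ points, $O^l=-1$ and $S=O+\dots+O^{l-1}$. Hence $S(1-O)=1+O$ and $\det(1-O)=2^b$. The last display therefore equals $\det(B_1B_2)$, where
$$B_1=\begin{pmatrix}1-Z&\ -(1+Z)\end{pmatrix},\qquad B_2=\begin{pmatrix}1\\O\end{pmatrix}.$$

We have $B_1B_1^*=2(1+ZZ^*)$ and $B_2^*B_2=2$. Let $\vartheta_1,\dots,\vartheta_{2h}$ be the principal angles between the ranges of $B_1^*$ and $B_2$ in $\mathbb C^{4h}$. Then $|\mathcal A|^2=\prod_i2\cos\vartheta_i$. If $W_1,W_2$ are the reflections in these two ranges, then $|\det(W_1+W_2)|=\prod_i(2\cos\vartheta_i)^2$. Thus
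$$|\mathcal A|^4=|\det(1-U)|,\qquad U=-W_1W_2 . \tag{3.3}$$

The $4h$ coordinates are the legs of the network. The reflection $W_2$ exchanges the two ends of each edge, up to sign. The reflection $W_1$ acts within the four legs of each vertex. Its diagonal vanishes, because each column of $(B_1B_1^*)^{-1/2}B_1$ has squared norm $1/2$. So $U$ is unitary, and a nonzero diagonal entry of $U^l$ requires a closed non-backtracking walk of length $l$ through that leg.

**Step 3: Proof of (a).** In a simple graph, $\operatorname{Tr}U=\operatorname{Tr}U^2=0$. As $\zeta$ runs over the eigenvalues of $U$, the numbers $y=|1-\zeta|^2\in[0,4]$ therefore have mean $2$ and second moment $6$. These are the moments of $\frac23\delta_1+\frac13\delta_4$.

Let $Q$ be the quadratic polynomial that matches the value and derivative of $\log$ at $1$, and its value at $4$. Since $\log'''>0$, the interpolation remainder gives $\log\le Q$ on $(0,4]$. The mean of $\log y$ is thus at most $\frac13\log4$, so $|\det(1-U)|\le2^{4h/3}$. By (3.2) and (3.3),
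$$|\operatorname{val}|\le\big((n+1)\Lambda N^{-1}(2N)^{2/3}\big)^h\prod_v\omega_v ,$$
which proves (a).

**Step 4: Proof of (b).** For $0<\varrho<1$ and $|\zeta|=1$, we have $\varrho|1-\zeta|^2\le|1-\varrho\zeta|^2$. Expanding the logarithm gives
$$\log|\det(1-U)|\le2h\log\frac1\varrho+\sum_{l\le L}|\operatorname{Tr}U^l|+\frac{4h\varrho^L}{1-\varrho}.$$
Every cycle of length at most $L$ meets a maximal disjoint family of such cycles, and that family has fewer than $L\eta h$ vertices. So at most $C_L\eta h$ legs lie on closed non-backtracking walks of length at most $L$. Hence $|\operatorname{Tr}U^l|\le C_L\eta h$ for $l\le L$.

Choose $\varrho$, then $L$, then $\eta$, so that $|\det(1-U)|\le2^{\gamma h/2}$. Now (3.2) gives the factor $(n+1)N^{-2/3-\gamma}(2N)^{\gamma/4}$ per vertex, which proves (b). ∎

### 3.3 Upper bound estimates

We simplify a connected network by two moves:

- *merging* two distinct vertices along two edges that join them;
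- *removing* a vertex with a loop, which produces a partial trace and joins its other two edges.

Both moves preserve connectivity. They end at a simple graph or at a bare circle, which has value $N$.

Call the exchange and parallel channels of an original vertex *wide*. For a merged vertex, only the channel $\mathsf c$ of Lemma 3.2(c) is wide. Two edges joining distinct vertices form a *free pair* if they occupy a side of a wide channel at both ends. We always merge a free pair when one exists.

The merges made before any other move replace *ladders* of chords by single chords. A ladder consists of $w\ge1$ chords that are consecutive on both strands, in the same or in reverse order. We call the network reached at this point the *skeleton*. The original network is determined by the skeleton and by the type and length $w_v$ of each ladder. Up to signs, the tensor of a ladder has coefficients $t^{*w_v}$.

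**Proposition 3.4.** *A connected network with $j\ge2$ chords, whose skeleton has $h$ vertices, satisfies*
$$|\operatorname{val}|\le\rho^j\Lambda^2, \tag{3.4}$$
$$|\operatorname{val}|\le\rho^jN^{1-\gamma h/8}. \tag{3.5}$$

*Proof.* By (3.1), Lemma 3.2 and induction, a vertex made of $w$ chords has $|R|\le\rho^w\Lambda$ and $\|R\|_{\mathsf c}\le\rho^w$ in every channel. Its partial traces are at most $\rho^w\epsilon$. If $w\ge2$, they are at most $\rho^w\max(\epsilon^2,\Lambda^2/N)=\rho^w\Lambda^2/N$.

If the reduction ends at a simple graph, Proposition 3.3(a) gives $|\operatorname{val}|\le\rho^j$. Otherwise the value is $N$ times a product of partial traces. Either one of these comes from a merged vertex, or there are at least two of them. Both cases give (3.4).

For (3.5), put $\nu=N^{-1/6}$. Say that a vertex has *weight* $\omega$ if

- $|R|\le\omega\Lambda$ and all its channel norms are at most $\omega$;
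- its partial traces, and its norms in channels that are not wide, are at most $\nu\omega$.

An original vertex has weight $\rho$. Since $\Lambda^2/N\le\nu^2$, Lemma 3.2 shows that a free merge gives weight $\omega_1\omega_2$, and any other merge gives weight $\nu\omega_1\omega_2$. Removing a vertex contributes a factor at most $\nu\omega$.

Starting from the skeleton, suppose that we make $f$ free merges and $g$ other moves, and that $h_0$ vertices remain. Then $h=f+g+h_0$, and Proposition 3.3(a) gives
$$|\operatorname{val}|\le N\rho^j\nu^gN^{-\gamma h_0/2}.$$
The skeleton has no free pair. A free merge destroys a free pair and creates none, since the wide sides of the new vertex were already wide. Any other merge creates at most two free pairs. A removal creates one new edge, and hence at most three free pairs. Thus $f\le3g$ and $g+h_0\ge h/4$. As $\nu\le N^{-\gamma/2}$, this proves (3.5). ∎

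There are of order $h^h$ skeletons, and $h$ can be as large as $M$, so (3.5) cannot be summed directly. The next bound compensates for this factorial growth.

**Proposition 3.5.** *To each connected skeleton with $h$ vertices one can assign an integer $0\le h'\le h$ with two properties. At most $C^hh^{h'}$ skeletons have given $(h,h')$. Every network with such a skeleton and with $j\le M$ chords satisfies*
$$|\operatorname{val}|\le N^{1-(1/3+\gamma/4)h'}\prod_v(Cw_v). \tag{3.6}$$

*Proof.* **Step 1: Opening short cycles.** To *split* a vertex, choose a matching of its incoming and outgoing legs and expand its tensor in the $P_I\otimes P_I$. Each term replaces the vertex by two edge segments carrying $P_I$. Given a cycle, we split one of its vertices as follows.

- If the cycle changes strand at some vertex, split that vertex along its strands. The coefficients have $\ell^1$ norm at most $Cw_v$, by Lemma 2.2. The number of circles is unchanged.
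- Otherwise the cycle is a whole circle, all of whose chords lead to other circles. Split one of its vertices by the other matching. The coefficients have $\ell^1$ norm at most $\Lambda$, by Lemma 3.2(a). The number of circles drops by one.

In both cases the rest of the cycle joins the two segments, so the network stays connected.

We proceed in rounds. If the current network has $m\ge1$ vertices and at least $\eta m$ disjoint cycles of length at most $L$, open all the cycles of one such family. Stop when this is no longer possible, and let $h'$ be the number of remaining vertices.

The second kind of splitting occurs at most $b-1$ times. Proposition 3.3(b), or the bound $N$ if $h'=0$, gives
$$|\operatorname{val}|\le N\Lambda^{b-1}N^{-(2/3+\gamma/2)h'}\prod_v(Cw_v). \tag{3.7}$$

**Step 2: Counting.** Consider a round that starts with $m$ vertices. To undo it, place at most $2m$ points on the edges of the resulting network, pair them, and specify the strands at each restored vertex. The placement has at most $C^m$ possibilities. Each point is within distance $L$ of its partner, along the rest of its cycle. So the pairing and the strands also have at most $C^m$ possibilities.

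The sizes $m$ decrease by a factor $1-\eta$ in each round, so they sum to at most $h/\eta$. There are at most $2^h$ sequences of sizes and at most $C^{h}h^{h'}$ final networks. This gives the count.

**Step 3: Removing the dependence on $b$.** In the skeleton, choose $b-1$ chords that form a spanning tree on the circles. Fix the sets on all other chords. The traces vanish unless the product around each circle is scalar, and this determines the class $\{I,I^c\}$ on each tree chord.

A ladder has direct norm at most $\Lambda^2/N$, by (3.1) and Lemma 3.2(c). Its coefficient on any one class is therefore at most $\Lambda^2/N^2$. Each circle gives at most $N$, so
$$|\operatorname{val}|\le N(\Lambda^2/N)^{b-1}\prod_v(Cw_v).$$
Since $\Lambda^3\le N$, the geometric mean of this bound and (3.7) gives (3.6). ∎

*Proof of Theorem 3.1.* Put $\kappa=\gamma/4$, and choose $\delta>0$ with $\rho^\kappa e^{2\delta}<1$. A network has at most $2j\le Ce^{\delta j}$ rootings. Raise (3.5) to the power $\kappa$ and (3.6) to the power $1-\kappa$, and multiply:
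$$|\operatorname{val}|\le N^{1-\kappa\gamma h/8}\,N^{-(1/3+\gamma/8)h'}\prod_v\big(Cw_v\rho^{\kappa w_v}\big).$$
Summing over the types and lengths of the ladders, with weight $e^{2\delta j}$, costs $C^h$. Since $h\le M\le N^{1/3+\gamma/8}$, the factor $h^{h'}$ in the number of skeletons is absorbed. So the skeletons with $h$ vertices contribute at most $N(CN^{-\kappa\gamma/8})^h$.

For a large constant $h_*$, the sum of this over $h>h_*$ is at most $1$. The finitely many skeletons with $h\le h_*$ contribute at most $C\Lambda^2$, by (3.4). ∎

## 4 Asymptotic equivalence of mixed moments

### 4.1 Choice of the edge and comparison of moments

Let $y_j=N^{-1}\mathbb E\operatorname{Tr}Y^{2j}$. Then $Ny_j$ is the sum of the values of the rooted networks with one circle and $j$ chords, and $y_1=\hat t(\emptyset)$. By Theorem 3.1,
$$\sum_{j=1}^My_j=\sigma-1+O(\epsilon N^{-\gamma}).$$
The left side is continuous in $\sigma$. By the intermediate value theorem, we can fix $\sigma=1+O(N^{-1/3-2\gamma})$ such that
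$$\sum_{j=1}^My_j=0,\qquad\text{and we set}\qquad E_n=2/\sqrt\sigma . \tag{4.1}$$
The two networks with one chord have values $Ny_1$ and $O(1)$. Including them, Theorem 3.1 gives
$$\sum_{\substack{\text{rooted connected networks}\\ 1\le j\le M}}e^{\delta j}|\operatorname{val}|\le CN^{2/3-\gamma}. \tag{4.2}$$

**Theorem 4.1.** *Fix $s\ge1$ and let $1\le\ell\le(\log N)^{3/5}$. With both sums taken over $k_1,\dots,k_s\ge1$ such that $\sum_i k_i\le2\ell N^{1/3}$,*
$$\sum\Big|\mathbb E\prod_i\operatorname{Tr}U_{k_i}(X_0/2)\Big|\le N^{2s/3}e^{C\ell^{3/2}}, \tag{4.3}$$
$$\sum\Big|\mathbb E\prod_i\operatorname{Tr}U_{k_i}(X/2)-\mathbb E\prod_i\operatorname{Tr}U_{k_i}(X_0/2)\Big|\le N^{2s/3-\gamma}e^{C\ell^{3/2}}. \tag{4.4}$$

*Proof.* We bound the terms of (2.1) without clusters and those with clusters. Each configuration has at most $M$ edges and chords in total.

**Step 1: Reduction.** Regard the plain discs and the clusters as the *nodes* of a graph. The degree $d_u$ of a node $u$ is its number of half-edges. Suppress the unmarked plain nodes of degree two, and record a length $w\ge1$ on each remaining edge. This leaves the power of $N$ in (2.1) unchanged.

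As there are no folds, unmarked plain nodes now have degree at least $3$. Marked plain nodes and unmarked clusters have degree at least $1$. We call an unmarked cluster of degree one a *bud*.

**Step 2: Cancellation in buds.** A bud has a single disc. Together with its edge, it is a subword $X_0^wY^{2j}X_0^w$, with nested gluings in opposite directions. Summed over the pairings of its letters, it contributes the scalar $y_j$.

The rest of the configuration, including the sign and the $k_i$, depends only on $m=w+j$. We therefore sum over $j<m$ before taking absolute values. By (4.1) and (4.2),
$$\sum_{m\le M}\Big|\sum_{j<m}y_j\Big|=\sum_{m\le M}\Big|\sum_{m\le j\le M}y_j\Big|\le\sum_{j\le M}j|y_j|\le CN^{-1/3-\gamma}. \tag{4.5}$$

After this step we take absolute values everywhere. Every component of the node graph contains a mark, and the bounds multiply over components. So it suffices to treat connected graphs with $s$ marks.

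**Step 3: Encoding.** Suppose that the graph has $V$ nodes, $E$ edges, $B$ buds and cycle rank $r=E-V+1$. Explore it from the first mark. Root each node at the item (half-edge or mark) through which it is first reached.

A cluster with $j$ chords and $d$ further items is specified by a rooted network and a placement of those items. There are at most $\binom{2j+d}{d}\le C^de^{\delta j}$ placements. By (4.2), the sum over all choices at a cluster $u$ is at most $C^{d_u+1}N^{2/3-\gamma}$.

These choices order the items at every node. The remaining data are a plane spanning tree with $2r$ extra half-edges, a pairing of these half-edges, and the twists, marks and node types. They have at most $C^{E+1}r^r$ possibilities. Finally, the $E'=E-B$ edges not ending at buds have at most $(\ell N^{1/3})^{E'}/E'!$ choices of lengths.

**Step 4: Power counting.** Each of these $E'$ edges carries $N^{-1}\cdot N^{1/3}$. Assign $N^{-1/3}$ to each of its ends. For the edge of a bud, use (4.5) and assign $N^{-1/3}$ to its other end. Up to factors $C^{d_u+1}$, the nodes then have the following weights.

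| Node | Weight |
|---|---|
| plain | $N^{1-d_u/3}$ |
| cluster other than a bud | $N^{2/3-\gamma-d_u/3}$ |
| bud | $N^{-\gamma}$ |

Put $x=\sum_u(d_u-3)_+$. By the degree constraints of Step 1, the product of the weights is at most
$$N^{2s/3}\,N^{-x/3}\,N^{-\gamma\#\text{clusters}}.$$
Moreover,
$$3(r-1)=E+\sum_u(d_u-3)\le E+x-2B\le E'+x .$$
Since $x\le2E\le N$, this gives
$$r^r\le C^{E+1}(E')^{E'/3}x^{x/3}\le C^{E+1}(E')^{E'/3}N^{x/3}.$$
Summing over $x$ and $r$ costs another $C^{E+1}$. The configurations with a cluster therefore contribute at most
$$N^{2s/3}\sum_{E',B\ge0}C^{E'+B+1}N^{-\gamma\max(B,1)}\,\frac{\ell^{E'}(E')^{E'/3}}{E'!}\le N^{2s/3-\gamma}e^{C\ell^{3/2}}.$$
Without clusters, $B=0$ and the factor $N^{-\gamma}$ is absent. This proves both bounds. ∎

### 4.2 Proof of Theorem 1.2

*Proof of (i).* Put $m=\lfloor N^{1/3}(\log N)^{4/7}\rfloor$. Call a sequence of polynomials $f=\sum_{k\le m}c_kU_k(x/2)$ *admissible* if
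$$|c_0|\le C/N,\qquad |c_k|\le CN^{-2/3}\exp(-ck^2N^{-2/3})\quad(k\ge1).$$
Let $f_1,\dots,f_s$ be admissible. Group the terms of $\prod_i\operatorname{Tr}f_i$ by the integer part $\ell$ of $N^{-1/3}\sum_i k_i$. Since $\sum_\ell e^{-c\ell^2+C\ell^{3/2}}<\infty$, Theorem 4.1 gives
$$\mathbb E\prod_i\operatorname{Tr}f_i(X_0)=O(1),\qquad \mathbb E\prod_i\operatorname{Tr}f_i(X)-\mathbb E\prod_i\operatorname{Tr}f_i(X_0)\to0. \tag{4.6}$$

**Step 1: An a priori bound.** Write $\max(2,\|X\|)=2\cosh\theta$ with $\theta\ge0$, and let $r=\lfloor N^{1/3}\rfloor$. The product formula for Chebyshev polynomials gives $U_r^4=\sum_{k\le4r}a_kU_k$, with $a_0=r+1$ and $0\le a_k\le(r+1)^2$. So the nonnegative polynomial $(U_r(x/2)/(r+1))^4$ is admissible. Also,
$$U_r(\cosh\theta)=\sum_{i=0}^re^{(r-2i)\theta}\ge\tfrac14(r+1)e^{r\theta/2}.$$
By (4.6), $\mathbb Ee^{2r\theta}=O(1)$. The event $\Omega=\{\theta\le N^{-1/3}\sqrt{\log N}\}$ thus has probability tending to one. The same holds for the corresponding event $\Omega_0$ for $X_0$.

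**Step 2: Exponential test functions.** Fix $\tau>0$ and put $u=\tau N^{2/3}$. In terms of modified Bessel functions,
$$e^{u(x-2)}=\sum_{k\ge0}\frac{k+1}{u}\,\pi_{k+1}\,U_k(x/2),\qquad \pi_k=e^{-2u}I_k(2u).$$
Shifting the contour in the Fourier integral for $\pi_k$ gives
$$\pi_k\le Cu^{-1/2}e^{-ak+2u(\cosh a-1)}\qquad(a\ge0).$$
Taking $a=k/4u$ shows that the truncation $f_\tau$ of this series at $k=m$ is admissible.

On the spectrum of $X$ we have $|U_k(x/2)|\le(k+1)e^{k\theta}$. Take $a=m/4u$, so that $\theta\le a/4$ on $\Omega$. The discarded terms then have trace at most $N^Ce^{-am/4}\le N^{-10}$.

Let $\xi_i$ be the eigenvalues of $N^{2/3}(X-2)$, with multiplicity, and let $\xi_i^0$ be those for $X_0$. By (4.6) and Cauchy–Schwarz, we may insert the indicators of $\Omega$ and $\Omega_0$. For all $\tau_1,\dots,\tau_s>0$ we obtain
$$\mathbb E\Big[\mathbf 1_\Omega\prod_{l=1}^s\sum_ie^{\tau_l\xi_i}\Big]-\mathbb E\Big[\mathbf 1_{\Omega_0}\prod_{l=1}^s\sum_ie^{\tau_l\xi^0_i}\Big]\to0, \tag{4.7}$$
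and both expectations are bounded.

**Step 3: Convergence of the eigenvalues.** We conclude as in [So]. By Lemma 2.1 and [RRV], the largest points of $\xi^0$ converge jointly to the Airy$_\beta$ process. For $\beta=4$, that process is dilated by $2^{2/3}$ and each point is doubled.

The bounds in (4.7) hold for every $s$ and all positive $\tau_l$, which gives uniform integrability. So the second expectation converges to the Laplace transform of the $s$-th moment measure of the limit. By (4.7) and the continuity theorem for Laplace transforms, the moment measures of $\xi$, restricted to $\Omega$, have the same limits.

Consequently all joint moments of the counts $\mathbf 1_\Omega\#\{i:\xi_i>x\}$ converge to those of the limiting process. The limiting counts have exponential tails. For $\beta=2$ they are sums of independent Bernoulli variables. The cases $\beta=1,4$ follow from the superposition and decimation identities of [FR]. The counts are therefore determined by their moments, and they converge jointly in distribution.

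This is the joint convergence of the largest eigenvalues of $X$. Since $H-E_n=(X-2)/\sqrt\sigma$ and $\sigma\to1$, part (i) follows. ∎

*Proof of (ii).* Write $H=\chi\widehat H$, where $\chi^2=D^{-1}\sum g_I^2$. The factors are independent, and the density of $\chi$ is at most $C\sqrt D$.

The hypothesis forces $q\ne n/2$ for large $n$, so the $P_I$ in $H$ are orthogonal and $N^{-1}\operatorname{Tr}\widehat H^2=1$. Hence $\|\widehat H\|\ge1$. By symmetry, $\lambda_1(\widehat H)\ge1$ with probability at least $1/2$. Given any such $\widehat H$, the variable $\lambda_1(H)$ has density at most $C\sqrt D$. Therefore
$$\mathbb P\big(|\lambda_1-E|\le KN^{-2/3}\big)\le\tfrac12+CK\sqrt D\,N^{-2/3}=\tfrac12+o(1),$$
uniformly in $E$. ∎

## 5 Further questions

(i) **The critical window.** When $D\asymp N^{4/3}$, the fluctuation of $\chi$ has the Tracy–Widom size. We expect the limit to be a Tracy–Widom variable plus an independent Gaussian.

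(ii) **Gaps below the threshold.** To leading order, a random rescaling does not affect $\lambda_1-\lambda_2$. Do the edge gaps remain universal for $\alpha<\alpha_*$?

(iii) **Other settings.** Non-Gaussian couplings, the joint law of the two parity sectors, and the bulk of the spectrum are not treated here.
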